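# Uniform rectifiability without Ahlfors regularity: a ball–box theorem for RCD spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hyde, Villa and Violo proved that bounded Ahlfors regular RCD spaces are uniformly rectifiable. We remove the Ahlfors regularity hypothesis, obtain constants that do not degenerate under collapse, and identify the model space. After removing an $\varepsilon$-fraction from both sides, every ball in an $\mathrm{RCD}(K,N)$ space is bi-Lipschitz equivalent to a rectangular Euclidean box, by a map that almost preserves normalized measure. The distortion depends only on $N$, $\varepsilon$ and the scale-invariant curvature bound.

## 1. Introduction

Let $(X,d,m)$ be an $\mathrm{RCD}(K,N)$ space with $N<\infty$, full support and more than one point. Let $n$ be its essential dimension. A map is *$L$-bi-Lipschitz* if it multiplies each distance by a factor in $[1/L,L]$.

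### Known results

By Cheeger–Colding [CC] for Ricci limits, and by Mondino–Naber [MN] and Bruè–Semola [BS] in general, almost all of $X$ is covered by countably many sets that embed $(1+\varepsilon)$-bi-Lipschitzly in $\mathbb R^n$.

Hyde, Villa and Violo [HVV] made this quantitative for bounded Ahlfors regular spaces: every ball contains one such set of definite relative measure. By Bate, Hyde and Schul [BHS], all but an $\varepsilon$-fraction of each ball then embeds in $\mathbb R^n$ with bounded distortion. These bounds depend on the Ahlfors regularity constant, so they degenerate under collapse even for smooth manifolds.

For collapsing sequences, the rescaling theorem of Kapovitch–Wilking [KW] and its extensions [J, DSZZ] describe the Gromov–Hausdorff limits at the first collapsing scale. Eriksson-Bique [EB] obtained volume-independent embeddings into higher-dimensional Euclidean spaces under two-sided sectional curvature bounds. The corresponding question for Ricci curvature is recorded in [Z, Question 13]. Recently, Ren [R] proved that the density $\theta$ of $m$ with respect to $\mathcal H^n$ satisfies $\log\theta\in L^2_{\rm loc}$.

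### New results

Fix $\kappa\ge1$. Let $B=B_r(o)$ be any ball with $Kr^2\ge-\kappa$ and, without loss of generality, $r\le2\operatorname{diam}X$. We assume neither Ahlfors regularity nor a lower volume bound. We write $|E|$ for Lebesgue measure.

**Theorem A (ball–box theorem).** There is a box $P=\prod_{j=1}^n[0,\ell_j]$, with $r=\ell_1\ge\dots\ge\ell_n>0$, with the following property. For every $\varepsilon\in(0,1)$ there are a compact set $W\subset B$ and an $L$-bi-Lipschitz map $\Phi:W\to P$, with $L=L(N,\kappa,\varepsilon)$, such that
$$m(W)\ge(1-\varepsilon)m(B),\qquad |\Phi(W)|\ge(1-\varepsilon)|P|,$$
and, for every Borel set $E\subset W$,
$$(1-\varepsilon)\frac{|\Phi(E)|}{|P|}\le\frac{m(E)}{m(B)}\le(1+\varepsilon)\frac{|\Phi(E)|}{|P|}.$$

**Theorem B (boundedly many almost isometric charts).** For every $\varepsilon\in(0,1)$ there are at most $M(N,\kappa,\varepsilon)$ disjoint compact subsets of $B$, of total measure at least $(1-\varepsilon)m(B)$, each of which embeds $(1+\varepsilon)$-bi-Lipschitzly in $\mathbb R^n$.

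For a box $R$ with sides $\ell_j$, put $v_R(s)=\prod_j\min(1,s/\ell_j)$.

**Theorem C (the box gives the volumes at all scales).** With $P$ as in Theorem A, let
$$\Gamma(x)=\sup_{0<s\le r}\left|\log\frac{m(B_s(x))}{m(B)\,v_P(s)}\right|.$$
Then $m\{x\in B:\Gamma(x)>\lambda\}\le Ce^{-c\lambda}m(B)$ for all $\lambda>0$, where $C,c>0$ depend only on $N,\kappa$. In particular, the mean oscillation of $\log\theta$ on $B$ is at most $C(N,\kappa)$.

The largest piece in Theorem B has measure at least $(1-\varepsilon)m(B)/M$. For Ahlfors regular spaces this recovers Theorems 1.1 and 1.2 of [HVV], now with a proportion independent of the regularity constant. Theorem A answers the embedding question above outside a set of small measure, with the optimal target dimension. To my knowledge, Theorems A and B are new even for smooth manifolds with $\mathrm{Ric}\ge0$.

The circle shows that the exceptional set in Theorem A is necessary, and that $L\to\infty$ as $\varepsilon\to0$. Flat tori show that boxes of every shape are needed. The space $([0,1],t^{N-1}dt)$, $N>1$, shows that the decay in Theorem C cannot be faster than exponential. Our constants come from compactness and are not explicit.

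### Method

We use downward induction on the number of Euclidean directions, as in [KW]. The main task is to show that distant fibres of an almost splitting map have comparable shapes at all smaller scales. We prove that the on-diagonal heat kernel is almost constant in the split directions, simultaneously for all times. We then apply the Euclidean Poincaré inequality to push-forward measures.

Lemma 3.1 adapts the Green function computation of [BS]; a related directional estimate appears in [R]. The push-forward argument is in the spirit of the level set estimates of [CCT]. The intermediate Proposition 5.2 is closely related to the volume comparison along geodesics in [CN, D]. Our proof of it uses no flows.

## 2. Conventions and tools

We may assume $N\ge2$. A *space* is an $\mathrm{RCD}(-\kappa,N)$ space with full support. The constants $C,c>0$ depend only on $N,\kappa$ and any displayed arguments. Convergence of spaces is pointed measured Gromov–Hausdorff convergence. The total variation norm of a measure is $\|\cdot\|$. We use the following known facts.

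**(T1)** [Stu, GMS] Spaces are proper and geodesic and satisfy the Bishop–Gromov inequality. Hence they are locally doubling, and the Vitali, Lebesgue and maximal theorems hold. Unless $X$ is a point, points and spheres are null. Pointed spaces with $m(B_1(o))=1$ form a compact class, and curvature bounds pass to limits.

**(T2)** [MN, AHT, BS, K] Almost every $x$ is *regular*: its only tangent is $\mathbb R^n$, and $\theta(x)=\lim_{s\to0}m(B_s(x))/(\omega_ns^n)$ exists in $(0,\infty)$. The essential dimension is lower semicontinuous under convergence. Below, "dimension" means essential dimension.

**(T3)** [G, MN] Lipschitz functions $w,w'\in D(\Delta)$ satisfy
$$\|\operatorname{Hess}w\|_2^2\le\|\Delta w\|_2^2+\kappa\|\nabla w\|_2^2,$$
and $\nabla w\cdot\nabla w'\in W^{1,2}$ has differential $\operatorname{Hess}w(\nabla w',\cdot)+\operatorname{Hess}w'(\nabla w,\cdot)$. The Hessian is local. If $KR^2\ge-\kappa$, there is a cutoff $0\le\varphi\le1$, equal to $1$ on $B_R(x)$ and supported in $B_{2R}(x)$, with $R|\nabla\varphi|+R^2|\Delta\varphi|\le C$.

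**(T4)** [JLZ, AHPT] For $0<t\le2$, the kernel $p_t$ of the heat semigroup $T_t$ satisfies
$$p_t(x,y)\ge\frac{c\,e^{-d(x,y)^2/3t}}{m(B_{\sqrt t}(x))},\qquad p_t+\sqrt t\,|\nabla_yp_t|+t|\Delta_yp_t|\le\frac{Ce^{-d(x,y)^2/5t}}{m(B_{\sqrt t}(x))}.$$
The maximal function $g^*=\sup_{0<s\le1}T_s|g|$ satisfies $\|g^*\|_2\le C\|g\|_2$ [Ste].

### Split sequences

All terms of our sequences have the same dimension $n$. For $k\ge1$, call $(X_i,o_i,u_i)$ *$k$-split* if:

- $X_i$ is $\mathrm{RCD}(K_i,N)$ with $K_i\to0$;
- $(X_i,o_i)$ converges to a product $(\mathbb R^k\times Z,\mathcal L^k\otimes m_Z,(0,z))$;
- the maps $u_i:B_{R_i}(o_i)\to\mathbb R^k$, with $R_i\to\infty$, are harmonic and converge locally uniformly to the projection.

Here $Z$ is a point or an $\mathrm{RCD}(0,N)$ space. The sequence is *flat* if the limit is $(\mathbb R^k,\mathcal L^k)$. A *$0$-split* sequence is any convergent sequence of spaces, with $Z$ its limit and $u_i$ trivial.

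We usually suppress the index $i$, and write $A=(\nabla u^a\cdot\nabla u^b)_{a,b}$. We use the theory of almost splitting maps in the following sequential form; see [AH], [ABS, Lemma 1.21] and [BPS, §3].

**(T5)**

(a) If $K_i\to0$ and $X_i\to\mathbb R^k$, each coordinate function is a locally uniform limit of harmonic functions on balls $B_{R_i}(o_i)$ with $R_i\to\infty$.

(b) In a $k$-split sequence, for each fixed $R$, the map $u$ is eventually $C$-Lipschitz on $B_R(o)$, and $\int_{B_R(o)}(|A-I|+|\operatorname{Hess}u|^2)\,dm\to0$.

(c) Suppose $K_i\to0$ and $m(B_1(o))=1$. Suppose $u$ is harmonic and $C$-Lipschitz on $B_{R_i}(o)$, with $R_i\to\infty$ and $u(o)=0$. If $\int_{B_R(o)}|A-I|\,dm\to0$ for every $R$, then a subsequence is $k$-split.

The *blow-up at $x$ and scale $s$* is $(X,\,d/s,\,m/m(B_s(x)),\,x,\,(u-u(x))/s)$.

Statements about sequences are meant for large $i$. The constants in $O(1)$, $\lesssim$ and $\approx$ may depend on the sequence and on fixed parameters. They do not depend on $i$, or on the points, radii, cubes and charts chosen in $X_i$. The notation $o(1)$ is uniform in the same sense. To prove such a bound, it suffices to make an arbitrary choice of these objects along an arbitrary subsequence, and prove the bound along a further subsequence.

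## 3. The heat kernel on the diagonal

Put $h_t(x)=p_t(x,x)$. By (T4), $c\le h_t(x)\,m(B_{\sqrt t}(x))\le C$ for $t\le1$.

**Lemma 3.1.** Let $w\in D(\Delta)$ be Lipschitz with compact support, and put $g=|\operatorname{Hess}w|+|\Delta w|$. For each $t\in(0,1]$, the function $h_t$ is locally Lipschitz and
$$|\nabla w\cdot\nabla\log h_t|\le Cg^*\quad\text{a.e.}$$

*Proof.* For $s\in[t/2,t)$ put $F=p_s(y,\cdot)$, $G=p_{t-s}(x,\cdot)$ and
$$I_{x,y}(s)=\int G\,\nabla w\cdot\nabla F\,dm.$$
Both $F$ and $G$ are $C^1$ curves in $W^{1,2}$. Integration by parts and (T3) give
$$\begin{aligned}I_{x,y}'(s)&=-\int\big(\Delta G\,\nabla w\cdot\nabla F+\Delta F\,\nabla w\cdot\nabla G+G\,\Delta F\,\Delta w\big)\,dm\\&=\int\big(2\operatorname{Hess}w(\nabla F,\nabla G)-\Delta w\,(\nabla F\cdot\nabla G+G\,\Delta F)\big)\,dm.\end{aligned}$$
By (T4), $\sqrt t\,|\nabla F|+t|\Delta F|\le Ch_t(y)$ and $|\nabla G|\le C(t-s)^{-1/2}p_{2(t-s)}(x,\cdot)$. Therefore
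$$\int_{t/2}^t|I_{x,y}'(s)|\,ds\le Ch_t(y)g^*(x).$$
As a function of $x$, $I_{x,y}(s)=T_{t-s}(\nabla w\cdot\nabla F)(x)$ tends in $L^2$ to $\nabla w\cdot\nabla p_t(y,\cdot)$ as $s\to t$. So for a.e. $x$, and all $y$ in a fixed countable dense set,
$$|\nabla w\cdot\nabla p_t(y,\cdot)|(x)\le Ch_t(y)g^*(x)+|I_{x,y}(t/2)|.\tag{3.1}$$

By (T4), the map $y\mapsto p_{t/2}(y,\cdot)=T_{t/4}p_{t/4}(y,\cdot)$ is locally Lipschitz into $W^{1,2}$. Hence $I_{x,y}(t/2)$ is continuous in $y$, and
$$|I_{x,x}(t/2)|=\tfrac12\Big|\int p_{t/2}(x,\cdot)^2\,\Delta w\,dm\Big|\le Ch_t(x)g^*(x).$$
Moreover,
$$h_t(x)-2p_t(y,x)+h_t(y)=\|p_{t/2}(x,\cdot)-p_{t/2}(y,\cdot)\|_2^2.$$
Thus $h_t$ is locally Lipschitz, and on each bounded set $|\nabla h_t-2\nabla p_t(y,\cdot)|\le\Lambda\,d(\cdot,y)$ a.e., with $\Lambda$ independent of $y$ in that set. Now let $y\to x$ in (3.1). ∎

**Lemma 3.2.** (a) If $0<s_0\le s\le1$ and $0<t\le1$, then $\int|\nabla p_s(x,\cdot)\cdot\nabla\log h_t|\,dm\le C(s_0)$.

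(b) In a $k$-split sequence with $k\ge1$, put
$$H=\sum_{a=1}^k\Big(|\operatorname{Hess}u^a|+\sup_{t\in\mathbb Q\cap(0,1]}|\nabla u^a\cdot\nabla\log h_t|\Big).$$
Then $\int_{B_{R_0}(o)}H^2\,dm\to0$ for every $R_0\ge1$.

*Proof.* (a) Apply Lemma 3.1 to $w=\varphi\,p_s(x,\cdot)$, where $\varphi$ is a cutoff for $B_1(y)$. By (T3), (T4) and Cauchy–Schwarz, the integral over $B_1(y)$ is at most
$$C(s_0)\,e^{-d(x,y)^2/10}\,\frac{m(B_2(y))}{m(B_1(x))}.$$
Sum over $y$ in a maximal $1$-separated set and use Bishop–Gromov.

(b) Fix $R\ge2R_0$ and take $w=\varphi u^a$, where $\varphi$ is a cutoff for $B_R(o)$. Then $\|g\|_1\le CR^Nm(B_1(o))$, and $g=|\operatorname{Hess}u^a|$ on $B_R(o)$. By (T4), on $B_{R_0}(o)$,
$$g^*\le\big(1_{B_R(o)}|\operatorname{Hess}u^a|\big)^*+C(R_0)R^Ne^{-cR^2}.$$
The first term tends to $0$ in $L^2$ by (T5b). Apply Lemma 3.1, let $i\to\infty$, and then let $R\to\infty$. ∎

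Call a Borel set $W$ *$M$-homogeneous* if
$$m(B_s(x))\le M\,m(B_s(y))\qquad\text{for all }x,y\in W\text{ and }s>0.$$
This notion is scale invariant. If $\operatorname{diam}W\le C$, Bishop–Gromov controls the radii $s\ge1$. In that case homogeneity is equivalent, up to a factor $C$ in $M$, to $h_t(x)\le Mh_t(y)$ for all $x,y\in W$ and all rational $t\in(0,1]$.

**Lemma 3.3.** There are $\varepsilon_0,r_*\in(0,1)$, depending only on $N,\kappa$, with the following property. Let $d(x_0,x_1)\le r_*$ and $r_0,r_1\in[s_0,1]$, where $s_0>0$. Suppose that $W_j\subset B_{r_j}(x_j)$ is $M$-homogeneous and has relative measure at least $1-\varepsilon_0$, for $j=0,1$. Then $W_0\cup W_1$ is $C(s_0,M)$-homogeneous.

*Proof.* By (T4), we can choose first $c$ and then $\varepsilon_0$ so that $T_{cr_j^2}1_{W_j}(x_j)\ge3/4$. We also choose $r_*$ so that $|T_1f(x_0)-T_1f(x_1)|\le1/4$ whenever $0\le f\le1$.

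Fix $t\le1$. The sets $\log h_t(W_0)$ and $\log h_t(W_1)$ lie in two intervals of length $C(M)$. It suffices to bound the distance $\Lambda$ between these intervals.

If $\Lambda>0$, choose a smooth $F:\mathbb R\to[0,1]$ with $|F'|\le2/\Lambda$ such that $f=F(\log h_t)$ equals $j$ on $W_j$. Then $|T_{cr_j^2}f(x_j)-j|\le1/4$. For $cr_j^2\le s\le1$, Lemma 3.2(a) gives
$$\Big|\frac d{ds}T_sf(x_j)\Big|=\Big|\int\nabla f\cdot\nabla p_s(x_j,\cdot)\,dm\Big|\le\frac{C(s_0)}\Lambda.$$
The integration by parts is justified by cutoffs, since this integrand, $|\nabla p_s|$ and $\Delta p_s$ are integrable. Integrating in $s$ yields $1\le3/4+C(s_0)/\Lambda$. ∎

## 4. Flat sequences

Consider a flat $k$-split sequence. Put $\Omega=(-3,3)^k$ and $Q_0=[-2,2)^k$. For $E\subset\Omega$ write
$$\widehat E=u^{-1}(E)\cap B_{4k}(o).$$
Then $B_1(o)\subset\widehat Q_0\subset\widehat\Omega\subset B_{7k/2}(o)$ and $m(\widehat\Omega)\to|\Omega|$. All cubes and boxes are parallel to the axes.

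Call $f$ *admissible* if $f\equiv1$, or if for some $a\in\mathbb R$ and $y\in X$,
$$f=\min\{1,(a-D_y)_+\},\qquad D_y=\sup_{t\in\mathbb Q\cap(0,1]}|\log h_t-\log h_t(y)|.$$
Put $\bar f=|\Omega|^{-1}\int_{\widehat\Omega}f\,dm$.

In the next proposition, $\rho(x)$ measures the size of the fibre of $u$ through $x$.

**Proposition 4.1.** There are Borel sets $G\subset\widehat Q_0$ of regular points, with $m(\widehat Q_0\setminus G)=o(1)$, and functions $\rho:G\to[0,\infty)$, with $\sup\rho=o(1)$, such that the following hold for $x\in G$.

(a) For every cube $Q$ with $u(x)\in Q\subset\Omega$ and every admissible $f$,
$$\big\|u_\#(fm|_{\widehat Q})-\bar f\,\mathcal L^k|_Q\big\|\le o(1)|Q|,$$
uniformly in $f$. In particular, $\|u_\#(m|_{\widehat Q})-\mathcal L^k|_Q\|\le o(1)|Q|$.

(b) For every $y\in\widehat\Omega$, $\ \big|d(x,y)-|u(x)-u(y)|\big|\le o(1)\,d(x,y)+\rho(x)$.

(c) For $0<s\le1$ we have $m(B_s(x))\le Cs^k$. If also $s\ge4\rho(x)$, then $m(B_s(x))\ge cs^k$.

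Along any subsequence, and for any points $x_i\in G$, we also have:

(d) If $\rho(x_i)>0$, the blow-ups at $x_i$ and scale $\rho(x_i)$ have a $k$-split subsequence whose factor $Z$ is compact and not a point.

(e) If $s_i>0$ and $m(B_s(x_i))\gtrsim s^k$ for $s_i<s\le1$, then $\rho(x_i)\lesssim s_i$.

*Proof.* By Lemma 3.2(b) and (T5b), there are positive numbers $\eta=o(1)$ with $\int_{B_{5k}(o)}(H+|A-I|)\,dm\le\eta^2$. Put
$$\nu=u_\#\big((H+|A-I|)\,m|_{\widehat\Omega}\big).$$
Let $G$ consist of the regular points $x\in\widehat Q_0$ such that
$$\nu(B_s(u(x)))\le\eta s^k\quad(s>0),\qquad\int_{B_s(x)}|A-I|\,dm\le\eta\,m(B_s(x))\quad(0<s\le1).\tag{4.1}$$

*Proof of (a).* Let $\chi$ be a smooth $[0,1]$-valued function of $A$, equal to $1$ for $|A-I|\le1/4$ and to $0$ for $|A-I|\ge1/2$. The matrix $J=\chi(A)A^{-1}$, extended by zero, satisfies $|J|\le C$ and $|\nabla J|\le CH$.

First let $f=F(\log h_{t_1},\dots,\log h_{t_l})$, where the $t_j\in(0,1]$ are rational and $F$ is smooth, with $0\le F\le1$ and $\sum_j|\partial_jF|\le1$. Then $|\nabla f\cdot\nabla u^b|\le H$. For $\psi\in C_c^\infty(\Omega)$, harmonicity of $u$ gives
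$$\begin{aligned}\int_{\widehat\Omega}f\chi(A)\,(\partial_a\psi)(u)\,dm&=\sum_b\int_{\widehat\Omega}fJ_{ab}\,\nabla u^b\cdot\nabla(\psi\circ u)\,dm\\&=-\sum_b\int_{\widehat\Omega}\psi(u)\,\nabla(fJ_{ab})\cdot\nabla u^b\,dm.\end{aligned}$$
So the measure $\mu_f=u_\#(f\chi(A)m|_{\widehat\Omega})$ satisfies
$$\Big|\int\partial_a\psi\,d\mu_f\Big|\le C\int|\psi|\,d\nu.$$
Every admissible function is a pointwise limit of functions of this form: take the supremum over finitely many times and mollify. Hence for every admissible $f$, the measure $\mu_f$ has a $BV$ density whose variation measure is at most $C\nu$.

Let $Q\subset\Omega$ be a cube of side $\ell$ with $\nu(Q)\le C\eta|Q|$. The Euclidean Poincaré inequality gives
$$\Big\|\mu_f|_Q-\frac{\mu_f(Q)}{|Q|}\mathcal L^k|_Q\Big\|\le C\eta\,\ell\,|Q|.\tag{4.2}$$
Since $1-\chi(A)\le4|A-I|$, we also have
$$\|u_\#(fm|_{\widehat Q})-\mu_f|_Q\|\le C\eta|Q|.\tag{4.3}$$
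By (4.1), these estimates apply to every cube in $\Omega$ containing $u(x)$. Join $Q$ to $\Omega$ by an increasing chain of cubes whose sides double at each step, except that the last step may be smaller. Summing (4.2) along the chain gives
$$\Big|\frac{\mu_f(Q)}{|Q|}-\frac{\mu_f(\Omega)}{|\Omega|}\Big|\le C\eta.$$
Together with (4.2) and (4.3), this proves (a).

Since $\nu(\Omega)\le\eta^2$, (4.2) and (4.3) also apply directly to $Q=\Omega$. They give $\|u_\#(m|_{\widehat\Omega})-\mathcal L^k|_\Omega\|=o(1)$. The weak maximal inequalities in $\mathbb R^k$ and in $X$ now show that $m(\widehat Q_0\setminus G)=o(1)$.

*Proof of (b) and (d).* Define
$$e(x,s)=\sup_{y\in B_s(x)}\big|d(x,y)-|u(x)-u(y)|\big|,$$
$$\rho(x)=\sup\big(\{0\}\cup\{s\in(0,1]:e(x,s)\ge s/2\}\big).$$
Flatness gives $\sup_G\rho=o(1)$.

Let $x_i\in G$ and $s_i\to0$, with $\rho(x_i)/s_i\to\lambda_0<\infty$. By (4.1) and (T5c), a subsequence of the blow-ups at $x_i$ and scale $s_i$ is $k$-split. Put $b=\sup_Zd_Z(z,\cdot)$. The product structure of the limit gives
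$$e(x_i,\lambda s_i)/s_i\to\min(\lambda,b)\qquad\text{for every }\lambda>0.$$
For $\lambda>\lambda_0$, the definition of $\rho$ and the monotonicity of $e$ give $\rho(x_i)/2\le e(x_i,\lambda s_i)\le\lambda s_i/2$. It follows that
$$b=\lambda_0/2.\tag{4.4}$$
Taking $s_i=\rho(x_i)$ proves (d).

Suppose (b) fails. Then along a subsequence there are $\tau>0$ and points $x_i,y_i$, with $s_i=d(x_i,y_i)$, such that
$$\big|s_i-|u(x_i)-u(y_i)|\big|>\tau s_i+\rho(x_i).$$
Flatness forces $s_i\to0$, and the Lipschitz bound gives $\rho(x_i)\le Cs_i$. Blowing up gives $b\ge\tau+\lambda_0$, contrary to (4.4).

*Proof of (c).* For $s\le c$, the ball $B_s(x)$ lies in $\widehat Q$ for a cube $Q$ of side $Cs$ centred at $u(x)$. So (a) and doubling give the upper bound. If $4\rho(x)\le s\le1$ and $Q\ni u(x)$ has diameter $s/4$, then (b) gives $\widehat Q\subset B_s(x)$. So (a) gives the lower bound.

*Proof of (e).* Otherwise $s_i/\rho(x_i)\to0$ along a subsequence. By the hypothesis and (c), the limit measure in (d) gives mass $\gtrsim t^k$ to $B_t(0,z)$ for all $t\le1$. This mass is at most $\omega_kt^km_Z(B_t(z))$. So $z$ is an atom of $m_Z$, contrary to (T1). ∎

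We record two consequences:

- If $k=n$, then $\rho\equiv0$ for large $i$, by (d) and lower semicontinuity of dimension.
- If $k<n$, then $\rho>0$ on $G$, by (c) and finiteness of $\theta$. The limits in (d) then have dimension in $\{k+1,\dots,n\}$.

## 5. Most of every ball is homogeneous

The following lemma passes from flat sequences to general ones.

**Lemma 5.1.** Let $0\le k\le j$ and $j\ge1$. Let $\Theta(X,o,u)\in[0,\infty]$ be a quantity that is unchanged when $m$ is multiplied by a constant. Suppose that $\Theta(X_i,o_i,(u_i^1,\dots,u_i^k))=O(1)$ along every flat $j$-split sequence.

Consider a $k$-split sequence with $j$-dimensional limit $Y$, a bounded open set $S\subset Y$, and $\gamma>0$. Then there are finitely many disjoint closed balls $\overline B_{r_\alpha}(y_\alpha)\subset S$, with $r_\alpha\le1$, and points $y_{\alpha,i}\to y_\alpha$, such that:

- the balls cover $S$ up to measure $\gamma$;
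- $\Theta=O(1)$ on the blow-ups of $X_i$ at $y_{\alpha,i}$ and scale $r_\alpha$.

*Proof.* For a.e. $y\in Y=\mathbb R^k\times Z$, the blow-ups of $Y$ at $y$ converge to $\mathbb R^j$, with the projection converging to the first $k$ coordinates. Fix such a $y$ and points $y_i\to y$. We claim that for every sufficiently small $r$, $\Theta=O(1)$ on the blow-ups at $y_i$ and scale $r$.

Otherwise there are $r_l\to0$ and arbitrarily large indices $i_l$ for which $\Theta\ge l$. If $i_l$ grows fast enough, these blow-ups converge to $\mathbb R^j$, and their maps converge to the first $k$ coordinates. Normalize the measures and complete the maps using (T5a). This gives a flat $j$-split sequence with $\Theta\to\infty$, a contradiction.

The lemma now follows from Vitali's theorem. ∎

**Proposition 5.2.** For every $\varepsilon>0$, every ball of radius at most $1$ in a space has a $C(\varepsilon)$-homogeneous subset of relative measure at least $1-\varepsilon$.

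*Proof.* Call a sequence of balls *good* if, for every $\varepsilon>0$, the balls have $O(1)$-homogeneous subsets of relative measure at least $1-\varepsilon$. For $1\le j\le n$, consider the following statements.

- $\mathrm F(j)$: in every flat $j$-split sequence, the balls $B_1(o)$ are good.
- $\mathrm L(j)$: in every convergent sequence with $j$-dimensional limit, the balls $B_{r_*/2}(o)$ are good.

When $K_i\to0$, rescaling shows that $\mathrm L(j)$ applies to balls of any fixed radius.

*$\mathrm F(j)$ implies $\mathrm L(j)$.* Assume $\varepsilon\le\varepsilon_0$. Let $\Theta$ be the infimum of the homogeneity constants of subsets of $B_1(o)$ with relative measure at least $1-\varepsilon/2$. Lemma 5.1, with $k=0$, almost covers $B_{r_*/2}(o)$ by finitely many disjoint balls of fixed radii. Each has an $O(1)$-homogeneous subset of relative measure at least $1-\varepsilon/2$. By Lemma 3.3, the union of these subsets is $O(1)$-homogeneous.

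*$\mathrm F(n)$ holds.* Here $\rho\equiv0$, so $G$ is $C$-homogeneous by Proposition 4.1(c).

*If $k<n$ and $\mathrm L(j)$ holds for all $j>k$, then $\mathrm F(k)$ holds.* Fix $\gamma>0$ and choose a single point $x\in G$. Let $Q$ be the cube of side $\rho(x)$ centred at $u(x)$. By Proposition 4.1(a)–(c),
$$m(\widehat Q)=(1+o(1))|Q|,\qquad\widehat Q\subset B_{C\rho(x)}(x),\qquad m(B_{C\rho(x)}(x))\le C|Q|.$$
Pass to a subsequence as in Proposition 4.1(d), and apply $\mathrm L(j)$ to the blow-ups. We obtain an $O(1)$-homogeneous set $W'\subset\widehat Q$ with $m(W')\ge(1-\gamma)|Q|$.

Choose $y\in W'$ and $a=O(1)$ with $D_y\le a-1$ on $W'$. The admissible function $f=\min\{1,(a-D_y)_+\}$ equals $1$ on $W'$. So Proposition 4.1(a) gives $\bar f\ge1-\gamma-o(1)$. Thus the $O(1)$-homogeneous set $\widehat\Omega\cap\{D_y<a\}$ covers $\widehat\Omega$ up to measure $C\gamma$. This proves $\mathrm F(k)$.

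By downward induction, all the statements $\mathrm L(j)$ hold. By compactness and (T2), the proposition follows for balls of radius $r=r_*/2$ in spaces of diameter at least $1/2$.

For a unit ball in such a space, take a maximal $r/4$-separated subset $\{x_\alpha\}$. It has at most $C$ points, and any two are joined by a chain in it with steps smaller than $r/2$. Consecutive balls $B_r(x_\alpha)$ overlap in a definite fraction of their measure. So their homogeneous subsets intersect, provided the exceptional fractions are small enough. The union of these subsets proves the proposition for the unit ball. The general case follows by rescaling, after reducing the radius to at most $2\operatorname{diam}X$. ∎

## 6. Construction of charts

Let $\lambda_R$ be normalized Lebesgue measure on a box $R$. A *chart* $(U,\phi,R)$ consists of a Borel set $U\subset X$, a box $R\subset\mathbb R^n$ and a bi-Lipschitz embedding $\phi:U\to R$. Its *defect* is
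$$\delta=\min_{a\ge0}\|\phi_\#(m|_U)-a\lambda_R\|.$$
The choice $a=m(U)$ gives a norm of at most $2\delta$.

The *error* of a finite family of charts with disjoint domains in a set $S$ is
$$m\Big(S\setminus\bigcup U\Big)+\sum\delta.$$
Subdividing a box into smaller boxes, and its chart accordingly, does not increase the error. Deleting a set of measure $t$ from the domains increases the error by at most $2t$.

**Lemma 6.1.** Let $(U,\phi,R)$ be an $L$-bi-Lipschitz chart with $U\subset B_r(o)$, where $r\le1$. Suppose that $m(U)\ge m(B_r(o))/L$ and $\delta\le m(U)/16$. Then for all $x$ in a subset of $U$ of measure at least $m(U)/2$,
$$C(L)^{-1}v_R(s)\le\frac{m(B_s(x))}{m(B_r(o))}\le C(L)\,v_R(s)\qquad(0<s\le r).$$
In particular, taking $s=r$, all sides of $R$ are at most $C(L)r$.

*Proof.* For probability measures $\mu,\mu'$ with bounded support, the $5r$-covering lemma gives
$$\mu\{x:\ 8\mu(B_{5s}(x))<\mu'(B_s(x))\text{ for some }s>0\}\le1/8.$$
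Let $\alpha$ and $\beta$ be the normalized restrictions of $m$ to $U$ and $B_{2r}(o)$. Put $\nu=\phi_\#\alpha$, so that $\|\nu-\lambda_R\|\le1/8$.

Apply the inequality to the pairs $(\alpha,\beta)$, $(\nu,\lambda_R)$ and $(\lambda_R,\nu)$. For $x$ outside a set of $\alpha$-measure at most $1/2$, and $z=\phi(x)$, we get
$$\beta(B_s(x))\le8\alpha(B_{5s}(x))\le8\nu(B_{5Ls}(z))\le64\lambda_R(B_{25Ls}(z)),$$
$$\lambda_R(B_{s/(5L)}(z))\le8\nu(B_{s/L}(z))\le8\alpha(B_s(x))\le CL\,\beta(B_s(x)).$$
To conclude, use $c\,v_R(s)\le\lambda_R(B_s(z))\le Cv_R(s)$, and $v_R(as)\le a^nv_R(s)$ for $a\ge1$. ∎

If the sides of a box $R$ are $\ell_1\ge\ell_2\ge\cdots$, then
$$\ell_1\cdots\ell_j=\min_{s>0}\frac{s^j}{v_R(s)},\tag{6.1}$$
with the minimum attained at $s=\ell_j$. Hence boxes with comparable functions $v_R$ have comparable ordered sides.

Given $u:S\to\mathbb R^k$, an *$M$-atlas of $S$* is a family of at most $M$ charts such that:

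- each chart is $M$-bi-Lipschitz and has $u$ as its first $k$ components;
- the domains lie in $S$ and have mutual distances at least $1/M$.

In a $k$-split sequence, call Borel sets $S_i\subset X_i$ *chartable* if the following hold for every $\gamma>0$.

**(I)** Up to measure $\gamma\,m(S_i)$, the set $S_i$ is covered by $O(1)$ Borel subsets that embed $(1+\gamma)$-bi-Lipschitzly in $\mathbb R^n$.

**(II)** The set $S_i$ has an $O(1)$-atlas with error at most $\gamma\,m(S_i)$.

Let $S$ be a nonempty bounded open subset of the limit. We write $S_i\to S$ if $m(S_i)\to m(S)$, and if $B_r(y_i)\subset S_i$ for large $i$ whenever $y_i\to y$ and $\overline B_r(y)\subset S$.

**Proposition 6.2.** In every $k$-split sequence, $k\ge0$, whose limit is not a point, all sets $S_i\to S$ are chartable.

*Proof.* Let $\mathrm L'(j)$ be the assertion for limits of dimension $j$. Let $\mathrm F'(j)$ be the assertion for the balls $B_1(o)$ in flat $j$-split sequences.

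First, $\mathrm F'(j)$ implies $\mathrm L'(j)$. Apply Lemma 5.1 with $\Theta$ the infimum of the bounds for which $B_1(o)$ satisfies (I) and (II) with parameter $\gamma/2$. Its hypothesis holds because an atlas for a map is also an atlas for the first $k$ components of that map. Scale the charts back, translate them so that their first components are $u$, and take the union of the finitely many families. The separation condition holds because the limiting closed balls are disjoint.

It remains to prove $\mathrm F'(k)$, assuming $\mathrm L'(j)$ for $k<j\le n$. Fix a flat $k$-split sequence and a small $\gamma>0$. We will prove (I) for $\widehat Q_0$ with uncovered measure at most $C\gamma$. We will also construct a box $P\subset\mathbb R^{n-k}$ and a single $O(1)$-bi-Lipschitz map $\Phi=(u,v):V\to Q_0\times P$, with $V\subset\widehat Q_0$, such that
$$\big\|\Phi_\#(m|_V)-\mathcal L^k|_{Q_0}\otimes\lambda_P\big\|\le C\gamma.\tag{6.2}$$

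This suffices. Choose finitely many disjoint closed cubes in the open unit ball of $\mathbb R^k$ that cover it up to measure $\gamma$. The restrictions of $\Phi$ over these cubes form an $O(1)$-atlas of $B_1(o)$ with error at most $C\gamma$, and $\gamma$ is arbitrary.

If $k=n$, then $u|_G$ does both jobs, by Proposition 4.1(a) and (b). Assume from now on that $k<n$.

**Step 1: a common scale.** By Proposition 5.2, rescaled, there is an $O(1)$-homogeneous set $W\subset G$ with $m(\widehat Q_0\setminus W)\le\gamma$. For $x,y\in W$, homogeneity and Proposition 4.1(c) give $m(B_s(x))\gtrsim s^k$ for $4\rho(y)\le s\le1$. So $\rho(x)\lesssim\rho(y)$ by Proposition 4.1(e). Choose $\sigma\in2^{\mathbb Z}$ with $\rho\approx\sigma$ on $W$. Then $\sigma=o(1)$.

Tile $Q_0$ by half-open cubes of side $\sigma$, and keep those that meet $u(W)$. For each kept cube $Q$, choose $x_Q\in W\cap\widehat Q$. By Proposition 4.1(a)–(c), there is $\Lambda=O(1)$, with $\Lambda\sigma\ge4\sup_W\rho$, such that
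$$m(\widehat Q)=(1+o(1))|Q|,\qquad\widehat Q\subset B_{\Lambda\sigma}(x_Q),\qquad m(B_{\Lambda\sigma}(x_Q))\approx\sigma^k.\tag{6.3}$$

Choose any kept cube for each $i$, and blow up at $x_Q$ and scale $\sigma$. By Proposition 4.1(d), a subsequence is $k$-split, with $Z$ compact and not a point. We may assume that the rescaled cubes converge; let $Q_\infty$ be the interior of their limit. The inclusion in (6.3) and the convergence of the maps give $\widehat Q\to Q_\infty\times Z$.

The induction hypothesis therefore applies. Since the cubes were arbitrary, (I) and (II) hold for all the sets $\widehat Q$, in the metric $d/\sigma$, with one bound $M=O(1)$. We scale these charts back to the metric $d$.

**Step 2: proof of (I).** Intersect the pieces in each $\widehat Q$ with $W$, and number them from $1$ to $M$, allowing empty pieces. Translate their embeddings $\phi$ so that $|\phi-(u,0)|\lesssim\sigma$.

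For an integer $a\ge2$, colour the cubes periodically with $a^k$ colours, so that distinct cubes of one colour are at distance at least $(a-1)\sigma$. For each colour and each number, take the union of the corresponding pieces and embeddings.

If $x,y$ in this union lie over different cubes, then $d(x,y)\ge c(a-1)\sigma$. Proposition 4.1(b) gives
$$\big||\phi(x)-\phi(y)|-d(x,y)\big|\le o(1)\,d(x,y)+O(\sigma).$$
For a sufficiently large $a=O(1)$, each combined map is therefore $(1+\gamma)$-bi-Lipschitz. There are at most $Ma^k$ of them, and their domains cover $\widehat Q_0$ up to measure $C\gamma$.

**Step 3: the boxes are comparable.** Take all the atlases of the sets $\widehat Q$ and intersect their domains with $W$. The resulting family has error at most $C\gamma$ in $\widehat Q_0$. Discard the charts with $m(U)<\gamma|Q|/M$ or $\delta>m(U)/16$. The error remains at most $C\gamma$.

Write the box of a remaining chart as $R_U\times P_U\subset\mathbb R^k\times\mathbb R^{n-k}$. By Proposition 4.1(a),
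$$\gamma|Q|/M\le m(U)\le|R_U\cap Q|+o(1)|Q|.$$
So all sides of $R_U$ are $\gtrsim\sigma$. By (6.3), Lemma 6.1 applies in $B_{\Lambda\sigma}(x_Q)$. It shows that all sides of $R_U\times P_U$ are $\lesssim\sigma$. Together with the homogeneity of $W$, it also gives
$$m(B_s(x))\approx s^k\,v_{P_U}(s)\qquad(0<s\le\Lambda\sigma)\tag{6.4}$$
for every $x\in W$ and every remaining chart.

The left side of (6.4) does not depend on the chart, and $v_{P_U}(s)\approx1$ for $s\ge\Lambda\sigma$. Now apply (6.1). After permuting coordinates, all the boxes $P_U$ have sides comparable to those of one box $P$, with sides $\ell_1\ge\dots\ge\ell_{n-k}$.

By (6.4) and Proposition 4.1(c), $m(B_s(x))\gtrsim s^k$ for $x\in W$ and $\ell_1<s\le1$. Proposition 4.1(e) then gives $\sigma\lesssim\ell_1$. Hence
$$\ell_1\approx\sigma.\tag{6.5}$$

**Step 4: stacking the boxes.** Choose a dyadic $\ell\le\sigma$, with $\ell\approx\sigma$, that is at most $\gamma$ times every side of every $R_U$. Subdivide the charts along the dyadic grid of side $\ell$ in $\mathbb R^k$.

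Discard the parts over grid cubes $q\not\subset R_U$. For each original chart, these parts have mass at most $2k\gamma\,m(U)+2\delta$. Over each $q\subset Q_0$ there are now at most $M$ nonempty charts. Discard all charts of mass less than $\gamma|q|/M$. The total error is still at most $C\gamma$.

Let $U_1,\dots,U_J$ be the remaining domains over $q$, and put $m_q=\sum_jm(U_j)$. If $J\ge1$, cut $P$ along its first coordinate into slabs $P^1,\dots,P^J$ with
$$|P^j|/|P|=m(U_j)/m_q.$$
These ratios are $\gtrsim1$. So the diagonal affine map from the fibre box of $U_j$ onto $P^j$ is $O(1)$-bi-Lipschitz. Compose the last $n-k$ components of the chart with this map. Together, the new charts define a map $\Phi=(u,v)$ into $Q_0\times P$.

Defects are unchanged by these affine maps. Hence the push-forward of $m$ under $\Phi$ is within $2\sum\delta$ of
$$\sum_q\sum_jm(U_j)\,\lambda_{q\times P^j}=\sum_qm_q\,\lambda_{q\times P}.$$
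By the error bound, and by Proposition 4.1(a) applied to $Q_0$,
$$\sum_q\big|m_q-|q|\big|\le\sum_q\big(m(\widehat q)-m_q\big)+\sum_q\big|m(\widehat q)-|q|\big|\le C\gamma.$$
This proves (6.2) for the union of the domains.

Finally, shrink each box $q\times P^j$ about its centre by the factor $1-\gamma$. Let $V$ be the set of points mapped into the shrunken boxes. The deleted region has relative volume at most $n\gamma$, so (6.2) still holds with a larger $C$.

To see that $\Phi$ is $O(1)$-bi-Lipschitz on $V$, take $x,y\in V$.

- If they lie in the same chart, the estimate is already known.
- If they lie in different charts over the same $q$, then $d(x,y)\approx\sigma$, by (6.3) and the separation in the atlas. Also $|\Phi(x)-\Phi(y)|\approx\sigma$, by (6.5) and the gaps between the shrunken slabs.
- If they lie over different cubes $q$, then $|u(x)-u(y)|\ge\gamma\ell\gtrsim\sigma$. Both $d(x,y)$ and $|\Phi(x)-\Phi(y)|$ are then comparable to $|u(x)-u(y)|$, by Proposition 4.1(b), the Lipschitz bound for $u$, and $\operatorname{diam}P\lesssim\sigma$.

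This proves $\mathrm F'(k)$ and completes the induction. ∎

## 7. Proofs of the theorems

Rescale so that $r=1$ and $m(B)=1$. Then $\operatorname{diam}X\ge1/2$. Any sequence of such pointed spaces has a subsequence of constant dimension $n$ that converges to a space $Y$ which is not a point. Along this subsequence, the balls $B$ are chartable, by Proposition 6.2 with $k=0$.

**Proof of Theorem B.** If no uniform bound $M$ existed, a sequence of counterexamples would contradict (I) with $\gamma=\varepsilon/2$. The pieces can be made disjoint, and then compact by inner regularity. ∎

**Proof of Theorem A.** We first claim that for each $\gamma>0$ there is a $C(\gamma)$-bi-Lipschitz chart $(V,\Phi,P_\gamma)$, with $V\subset B$ and with the longest side of $P_\gamma$ equal to $1$, such that
$$\|\Phi_\#(m|_V)-\lambda_{P_\gamma}\|\le\gamma.\tag{7.1}$$
By compactness, it suffices to obtain distortion $O(1)$ and the bound $C\gamma$ along a convergent sequence as above. We follow Steps 3 and 4 with $k=0$.

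Take an atlas from (II), and intersect its domains with an $O(1)$-homogeneous set $W'\subset B$ of measure at least $1-\gamma$. Discard charts of small mass or large defect as in Step 3. By Lemma 6.1 and (6.1), the remaining boxes are comparable to one box $P_\gamma$, whose longest side is $\ell_1\lesssim1$. Moreover, $m(B_s(x))\approx v_{P_\gamma}(s)$ for $x\in W'$ and $s\le1$.

If $\ell_1\to0$ along a subsequence, then $Y$ would have an atom. Hence $\ell_1\approx1$. Stack the charts in slabs of $P_\gamma$ proportional to their masses, and shrink the slabs as in Step 4. Points in different charts are at distance $\approx1$ in both the source and the target. A final dilation makes $\ell_1=1$. This proves the claim.

Next we make the box independent of $\gamma$. Fix a $C$-homogeneous set $W_*\subset B$ with $m(W_*)\ge9/10$. For $\gamma\le1/100$, Lemma 6.1 applies to the chart in (7.1), and the set it provides meets $W_*$. Therefore
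$$C(\gamma)^{-1}v_{P_\gamma}(s)\le m(B_s(x))\le C(\gamma)\,v_{P_\gamma}(s)\qquad(x\in W_*,\ 0<s\le1).\tag{7.2}$$
Put $P=P_{1/100}$, with its sides in decreasing order. By (6.1), each $P_\gamma$ is mapped onto $P$ by a $C(\gamma)$-bi-Lipschitz affine map. So (7.1) holds with $P$ in place of $P_\gamma$.

Take $\gamma=\varepsilon^2/100$, and write $\Phi_\#(m|_V)=f\lambda_P+\mu^s$ with $\mu^s$ singular. By (7.1) and Chebyshev's inequality, there is a Borel set $E_0\subset\Phi(V)$ with
$$\mu^s(E_0)=0,\qquad|f-1|\le\varepsilon\ \text{ on }E_0,\qquad\lambda_P(E_0)\ge1-\gamma/\varepsilon.$$
Also $m(\Phi^{-1}(E_0))\ge1-\gamma/\varepsilon-\gamma$. A sufficiently large compact subset $W$ of $\Phi^{-1}(E_0)$ has all the required properties. ∎

**Proof of Theorem C.** We use the John–Nirenberg argument. Put $E_\lambda=\{x\in B:\Gamma(x)>\lambda\}$. By (7.2) with $\gamma=1/100$, there is $C_0=C_0(N,\kappa)$ with $m(E_{C_0})\le1/10$.

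Let $\lambda\ge C_0$. For a.e. $x\in E_\lambda$, the continuous function
$$s\mapsto\frac{m(E_\lambda\cap B_s(x))}{m(B\cap B_s(x))}$$
tends to $1$ as $s\to0$ and is at most $1/10$ at $s=2$. So it equals $1/2$ at some radius smaller than $2$. Among the balls obtained in this way, choose disjoint balls $B_\alpha$ such that the balls $5B_\alpha$ cover almost all of $E_\lambda$.

Since $X$ is geodesic, $B\cap B_\alpha$ contains a ball of half the radius of $B_\alpha$. Hence $m(5B_\alpha)\le Cm(B\cap B_\alpha)$. Apply Proposition 5.2 after rescaling, with $100\kappa$ in place of $\kappa$. It gives $M=M(N,\kappa)\ge2$ and $M$-homogeneous sets $W_\alpha\subset5B_\alpha$ with
$$m(5B_\alpha\setminus W_\alpha)\le\tfrac14m(B\cap B_\alpha).$$
Each $W_\alpha$ meets $B\setminus E_\lambda$, so $\Gamma\le\lambda+\log M$ on $W_\alpha$. Consequently,
$$m(E_{\lambda+\log M})\le\tfrac14\sum_\alpha m(B\cap B_\alpha)=\tfrac12\sum_\alpha m(E_\lambda\cap B_\alpha)\le\tfrac12m(E_\lambda).$$
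Iteration gives the exponential bound.

Finally, letting $s\to0$ in the definition of $\Gamma$ gives
$$\Big|\log\theta-\log\frac{m(B)}{\omega_n|P|}\Big|\le\Gamma\quad\text{a.e. on }B.$$
This bounds the mean oscillation of $\log\theta$. ∎

## References

[ABS] G. Antonelli, E. Bruè, D. Semola, *Volume bounds for the quantitative singular strata of non collapsed RCD metric measure spaces*, Anal. Geom. Metr. Spaces 7 (2019).

[AH] L. Ambrosio, S. Honda, *Local spectral convergence in RCD\*(K,N) spaces*, Nonlinear Anal. 177 (2018).

[AHPT] L. Ambrosio, S. Honda, J. Portegies, D. Tewodrose, *Embedding of RCD\*(K,N) spaces in L² via eigenfunctions*, J. Funct. Anal. 280 (2021).

[AHT] L. Ambrosio, S. Honda, D. Tewodrose, *Short-time behavior of the heat kernel and Weyl's law on RCD\*(K,N) spaces*, Ann. Global Anal. Geom. 53 (2018).

[BHS] D. Bate, M. Hyde, R. Schul, *Uniformly rectifiable metric spaces*, arXiv:2306.12933.

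[BPS] E. Bruè, E. Pasqualetto, D. Semola, *Rectifiability of the reduced boundary for sets of finite perimeter over RCD(K,N) spaces*, J. Eur. Math. Soc. 25 (2023).

[BS] E. Bruè, D. Semola, *Constancy of the dimension for RCD(K,N) spaces via regularity of Lagrangian flows*, Comm. Pure Appl. Math. 73 (2020).

[CC] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below. III*, J. Differential Geom. 54 (2000).

[CCT] J. Cheeger, T. Colding, G. Tian, *On the singularities of spaces with bounded Ricci curvature*, Geom. Funct. Anal. 12 (2002).

[CN] T. Colding, A. Naber, *Sharp Hölder continuity of tangent cones for spaces with a lower Ricci curvature bound and applications*, Ann. of Math. 176 (2012).

[D] Q. Deng, *Hölder continuity of tangent cones in RCD(K,N) spaces and applications to nonbranching*, Geom. Topol. 29 (2025).

[DSZZ] Q. Deng, J. Santos-Rodríguez, S. Zamora, X. Zhao, *Margulis lemma on RCD(K,N) spaces*, arXiv:2308.15215.

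[EB] S. Eriksson-Bique, *Quantitative bi-Lipschitz embeddings of bounded-curvature manifolds and orbifolds*, Geom. Topol. 22 (2018).

[G] N. Gigli, *Nonsmooth differential geometry*, Mem. Amer. Math. Soc. 251 (2018).

[GMS] N. Gigli, A. Mondino, G. Savaré, *Convergence of pointed non-compact metric measure spaces and stability of Ricci curvature bounds and heat flows*, Proc. Lond. Math. Soc. 111 (2015).

[HVV] M. Hyde, M. Villa, I. Y. Violo, *Ricci curvature bounded below and uniform rectifiability*, arXiv:2311.09907.

[J] D. Jansen, *Existence of typical scales for manifolds with lower Ricci curvature bound*, arXiv:1703.09590.

[JLZ] R. Jiang, H. Li, H. Zhang, *Heat kernel bounds on metric measure spaces and some applications*, Potential Anal. 44 (2016).

[K] Y. Kitabeppu, *A sufficient condition to a regular set being of positive measure on RCD spaces*, Potential Anal. 51 (2019).

[KW] V. Kapovitch, B. Wilking, *Structure of fundamental groups of manifolds with Ricci curvature bounded below*, arXiv:1105.5955.

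[MN] A. Mondino, A. Naber, *Structure theory of metric measure spaces with lower Ricci curvature bounds*, J. Eur. Math. Soc. 21 (2019).

[R] T. Ren, *The regular set of Ricci limit spaces*, arXiv:2610.41449.

[Ste] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood–Paley Theory*, Princeton University Press, 1970.

[Stu] K.-T. Sturm, *On the geometry of metric measure spaces. II*, Acta Math. 196 (2006).

[Z] V. Zolotov, *Bi-Lipschitz embeddings of SRA-free spaces into Euclidean spaces*, arXiv:1906.02477.
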